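\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem*{main-theorem}{Main Theorem}
\newtheorem*{voisin}{Voisin's Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[Stable birational types and isogenies]{Stable birational types of Artin--Mumford threefolds and isogenies of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(a,b\in\CC[t]\) be very general polynomials of even degrees \(\deg a\geq 6\) and \(\deg b\geq 4\). The conic bundles \(w^2=a(t)(x^2-\lambda)u^2+b(t)(x^2-1)v^2\) give a smooth projective family of stably irrational, rationally connected threefolds over \(\CC\setminus\{0,1\}\). We prove that two fibers are stably birational if and only if the elliptic curves \(y^2=(x^2-1)(x^2-\lambda)\) are related by an isogeny of odd degree which respects a marked point of order two. In particular, every stable birational class in the family is countable and dense. In a second family, one stably irrational class contains infinitely many birational types.
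\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Stable birational types in families}

Two varieties \(X\) and \(X'\) are \textbf{stably birational} if \(X\times\PP^r\) is birational to \(X'\times\PP^{r'}\) for some \(r,r'\). Let \(\mathcal{X}\to B\) be a smooth projective family of complex varieties whose very general fiber is not stably rational. Shinder \cite{shinder} began the study of the following problem; see also the introduction of \cite{voisin}.
\begin{quote}
Describe the set of pairs \((s,s')\in B\times B\) such that \(\mathcal{X}_s\) and \(\mathcal{X}_{s'}\) are stably birational.
\end{quote}
By Nicaise and Shinder \cite{ns}, this set is a countable union of closed subsets. For rationally connected fourfolds it need not be closed, since the rational fibers can be dense \cite{hpt}. Rationally connected curves and surfaces are rational. This leaves dimension three.

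\subsection{Voisin's theorem}

For threefolds, stable rationality is not a deformation invariant \cite{hkt}, even for cubics \cite{tz}. These examples go back to the stably rational, irrational threefolds of \cite{bctss}. On the other fibers, the known results say that the equivalence relation is small. Two very general hypersurfaces of given degree and dimension are not stably birational as soon as one of them is stably irrational \cite{shinder,schreieder}. The strongest result of this kind is recent.

\begin{voisin}\cite[Theorem 1.3]{voisin}
Let \(X\) be a very general cubic threefold, quartic threefold or sextic double solid. Every smooth member of the same family which is stably birational to \(X\) is isomorphic to \(X\). A very general quartic double solid is stably birational to only finitely many smooth quartic double solids.
\end{voisin}

The proof shows that the two intermediate Jacobians are isogenous, and then that such isogenies are rare. One may ask whether an isogeny can conversely produce a stable birational equivalence, and whether the stable birational classes in a family of rationally connected threefolds are always closed. We answer both questions by solving Shinder's problem completely for one family.

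\subsection{Adding two symbols}
\label{ssec:setup}

Put \(\Lambda=\CC\setminus\{0,1\}\). For \(\lambda\in\Lambda\) write
\[
 q_1=x^2-1,\qquad q_2=x^2-\lambda.
\]
Let \(a,b\in\CC[t]\) be coprime separable polynomials of positive even degree. Consider the conic
\begin{equation}\label{eq:conic}
 w^2=a(t)q_2(x)\,u^2+b(t)q_1(x)\,v^2
\end{equation}
over \(\CC(t,x)\). Its Brauer class is the sum of the symbols \((a,q_1)\) and \((b,q_2)\). Its function field is that of a smooth projective rationally connected threefold \(X_\lambda\), and these threefolds form a smooth projective family over \(\Lambda\) (Section \ref{ssec:models}). As in the example of Artin and Mumford \cite{am}, either symbol defines a nonzero class in \(\Br X_\lambda\).

Let \(E_\lambda\) be the elliptic curve \(y^2=q_1q_2\) with origin \(O=(1,0)\). The point \(T_\lambda=(-1,0)\) has order two.

\begin{definition}
We write \(\lambda\sim\lambda'\) if there is an isogeny \(E_\lambda\to E_{\lambda'}\) of odd degree which sends \(T_\lambda\) to \(T_{\lambda'}\).
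\end{definition}

\subsection{Main result}

\begin{main-theorem}
Assume that \(\deg a\geq 6\), that \(\deg b\geq 4\), and that the roots of \(a\) are algebraically independent over the field generated by the roots of \(b\). For all \(\lambda,\lambda'\in\Lambda\) the following are equivalent:
\begin{enumerate}[(i)]
 \item \(X_\lambda\) and \(X_{\lambda'}\) are stably birational;
 \item \(X_\lambda\times\PP^5\) and \(X_{\lambda'}\times\PP^5\) are birational;
 \item \(\lambda\sim\lambda'\).
\end{enumerate}
No \(X_\lambda\) is stably rational. Every stable birational class is a countable subset of \(\Lambda\) which is dense in the Euclidean topology.
\end{main-theorem}

No generality is imposed on \(\lambda\) or \(\lambda'\). To our knowledge, this is the first family of rationally connected threefolds in which a stable birational class is shown not to be closed. The equivalences are not birational equivalences in disguise. In a second family we obtain infinitely many pairwise non-birational threefolds which are stably birational to one another and are not stably rational (Theorem \ref{thm:birational}). We do not decide whether the stably \emph{rational} fibers in a family of threefolds can form a proper dense subset, a question raised for cubics in \cite{tz}.

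The proof of (iii)\(\Rightarrow\)(ii) uses the descent method of Colliot-Th\'el\`ene and Sansuc \cite{cts}. The generic fiber of \(X_\lambda\) over the \(t\)-line is a conic bundle with four degenerate fibers, and its descent varieties are intersections of two quadrics. Such varieties are rational once they have a point. This is due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer for Ch\^atelet surfaces \cite{ctssd}, and to Tschinkel and Zhang for universal torsors over quartic del Pezzo surfaces \cite{tz}. We prove directly the case that we need. The point is supplied by the map which an isogeny induces on the \(x\)-line.

For the converse we multiply the Brauer class by a class of degree one on an auxiliary curve. Such products were used for other purposes by Gabber \cite[Appendix]{ct-gabber}; see also \cite{bo}. We show that their vanishing detects the isogeny class of \(E_\lambda\).

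\subsection{Outline of paper}

Section \ref{sec:prelims} collects facts on symbols, quadrics and specialization. Sections \ref{sec:curves} and \ref{sec:threefolds} describe the curves \(E_\lambda\) and the threefolds \(X_\lambda\). Section \ref{sec:equivalence} constructs the stable birational maps. Section \ref{sec:recover} proves the converse and the Main Theorem. Section \ref{sec:birational} compares stable birational and birational equivalence. Section \ref{sec:special} treats a family of nodal Fano threefolds and an explicit isogeny.

\section{Preliminaries}
\label{sec:prelims}

All fields contain an algebraically closed field of characteristic zero. In particular \(-1\) is a square.

\subsection{Symbols}

For \(f_1,\ldots,f_n\in L^\ast\) we write \((f_1,\ldots,f_n)\in H^n(L,\ZZ/2)\) for the cup product of their square classes. We identify \(H^2(L,\ZZ/2)\) with the \(2\)-torsion of \(\Br L\). The group \(H^n(L,\ZZ/2)\) injects into \(H^n(L(s),\ZZ/2)\). If \(k\) is algebraically closed, then \(\Br k(s)=0\) by Tsen's theorem.

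If \(C\) is a smooth conic over \(L\), then \(\Br L\to\Br C\) is surjective, and its kernel is generated by the class of \(C\). The Brauer group of a smooth projective complex variety is the unramified Brauer group of its function field. It does not change under purely transcendental extensions. See \cite[Chapters 6 and 7]{ctsk} for these facts.

\begin{lemma}\label{lem:specialize}
Let \(R\) be a valuation ring of any rank, with fraction field \(L\) and residue field \(\kappa\). Let \(f,g,h\in R^\ast\). If \((f,g,h)=0\) over \(L\), then \((\bar f,\bar g,\bar h)=0\) over \(\kappa\).
\end{lemma}

\begin{proof}
By \cite[Theorem 12.2]{ms}, the symbol \((f,g,h)\) vanishes if and only if \(h\) is a reduced norm of the quaternion algebra \((f,g)\). Equivalently, the form \(\langle 1,f,g,fg,h\rangle\) is isotropic. Divide an isotropic vector by a coordinate of least valuation and reduce it.
\end{proof}

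\subsection{Intersections of two quadrics}

We use Albert's theorem \cite[Chapter III, Theorem 4.8]{lam} in the following form. A nondegenerate quadratic form of rank six and trivial discriminant is isotropic if its Clifford invariant is the class of a quaternion algebra.

\begin{lemma}\label{lem:quadrics}
Let \(Q_0,Q_1\) be quadratic forms in eight variables over \(L\). Let \(V\) be a geometrically integral open subset of \(\{Q_0=Q_1=0\}\subset\PP^7\) which lies in no hyperplane over \(\overline L\). Assume that:
\begin{enumerate}[(i)]
 \item there is a point \(p\in V(L)\) at which \(dQ_0\) and \(dQ_1\) are independent;
 \item the form \(sQ_0-Q_1\) over \(L(s)\) is nondegenerate of trivial discriminant, and its Clifford invariant is the class of a quaternion algebra.
\end{enumerate}
Then \(V\) is rational of dimension five over \(L\).
\end{lemma}

\begin{proof}
Choose coordinates with \(p=[1:0:\cdots:0]\). Then \(Q_j=z_0\ell_j+R_j\), where \(\ell_j\) and \(R_j\) are forms in \(z=(z_1,\ldots,z_7)\), and \(\ell_0,\ell_1\) are independent. Where \(\ell_0\neq0\), eliminate \(z_0\) and put \(s=\ell_1/\ell_0\). The equations become
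\[
 s\ell_0(z)-\ell_1(z)=0,\qquad sR_0(z)-R_1(z)=0.
\]
Since \(V\) lies in no hyperplane, \(s\) is a nonconstant rational function on \(V\). So \(L(V)\) is the function field of the quadric over \(L(s)\) given by these two equations. It is defined by the form of rank six which \(sQ_0-Q_1\) induces on \(p^\perp/p\). This form is Witt equivalent to \(sQ_0-Q_1\), so it is isotropic by Albert's theorem. A smooth quadric with a point is rational.
\end{proof}

\subsection{Specialization of stable rationality}

The following result is used only in Section \ref{sec:birational}.

\begin{theorem}[\cite{ns}]\label{thm:ns}
Let \(\mathcal{Y}\) be a proper, strictly semistable scheme over \(\CC[[\varepsilon]]\) whose geometric generic fiber is stably rational. Let \(Y_i\), \(i\in I\), be the components of the special fiber. Then
\[
 \sum_{\emptyset\neq J\subset I}(-1)^{|J|-1}\Bigl[\bigcap_{i\in J}Y_i\Bigr]=[\mathrm{pt}]
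\]
in the free abelian group on the stable birational classes of complex varieties.
\end{theorem}

\section{The Curves \(E_\lambda\)}
\label{sec:curves}

Put \((e_1,e_2,e_3,e_4)=(1,-1,\sqrt\lambda,-\sqrt\lambda)\). The function \(x\) is the quotient map \(E_\lambda\to E_\lambda/\{\pm1\}=\PP^1\), and \(E_\lambda[2]\) consists of the points \((e_i,0)\).

\subsection{Odd isogenies}

An isogeny of odd degree is bijective on \(2\)-torsion, and its dual induces the inverse bijection. Hence \(\sim\) is an equivalence relation.

\begin{lemma}\label{lem:dense}
Every class of \(\sim\) is countable and dense in \(\Lambda\).
\end{lemma}

\begin{proof}
Countability is clear. The cross ratio of \((1,-1,\rho,-\rho)\) is \((1-\rho)^2/(1+\rho)^2\). This defines an unramified double cover \(\CC\setminus\{0,\pm1\}\to\CC\setminus\{0,1\}\). Lift the modular covering of \(\CC\setminus\{0,1\}\) by the upper half plane \(\mathbb H\) to this cover, and put \(\lambda=\rho^2\). We obtain a continuous surjection \(\lambda\colon\mathbb H\to\Lambda\) with
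\[
 (E_{\lambda(\omega)},T_{\lambda(\omega)})\cong(\CC/(\ZZ+\omega\ZZ),1/2).
\]
Let \(\omega'=(l\omega+m)/n\), where \(l,n\) are odd positive integers and \(m\in\ZZ\). Multiplication by \(n\) is an isogeny \(\CC/(\ZZ+\omega'\ZZ)\to\CC/(\ZZ+\omega\ZZ)\) of degree \(ln\) which sends \(1/2\) to \(1/2\). The points \(\omega'\) are dense in \(\mathbb H\).
\end{proof}

The next lemma is Jacobi's classical description of transformations of odd order.

\begin{lemma}\label{lem:lattes}
Let \(f\colon E_\lambda\to E_{\lambda'}\) be an isogeny of odd degree, and write \(f(e_i,0)=(e_i',0)\). There are a nonconstant \(\psi\in\CC(x)\) and \(g_1,\ldots,g_4\in\CC(x)^\ast\) such that
\[
 \frac{(x-e_i)\,g_i^2}{\psi-e_i'}
\]
is independent of \(i\).
\end{lemma}

\begin{proof}
As \(f\) commutes with \(-1\), it descends to a map \(\psi\colon\PP^1\to\PP^1\). Let \(P\) be a point with \(f(P)=(e_i',0)\). Since \(f\) is \'etale, \(\psi\circ x\) has ramification index two at \(P\). So \(\psi\) is unramified at \(x(P)\) if \(P\in E_\lambda[2]\), and has ramification index two there otherwise. The first case occurs only for \(P=(e_i,0)\). Thus \(\psi^\ast[e_i']=[e_i]+2D_i\) for a divisor \(D_i\). The function
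\[
 \frac{(\psi-e_i')(x-e_1)}{(\psi-e_1')(x-e_i)}
\]
has divisor \(2(D_i-D_1)\), so it is a square \(g_i^2\).
\end{proof}

\subsection{An \'etale double cover}
\label{ssec:cover}

We regard \(H^1(Y,\ZZ/2)\), for a smooth projective curve \(Y\), as a group of square classes in the function field of \(Y\). A basis of \(H^1(E_\lambda,\ZZ/2)\) is
\[
 \tau=(x^2-1),\qquad\theta=\bigl((x-1)(x-\sqrt\lambda)\bigr).
\]
Let \(F_\lambda\) be the smooth projective curve
\[
 y_1^2=z^2-1,\qquad y_2^2=z^2-\lambda.
\]
The map \(\pi\colon F_\lambda\to E_\lambda\) given by \((x,y)=(z,y_1y_2)\) is the \'etale double cover with class \(\tau\). We choose an origin of \(F_\lambda\) over \(O\), and put
\[
 \chi_\lambda=\pi^\ast\theta=\bigl((z-1)(z-\sqrt\lambda)\bigr)\neq0.
\]

\begin{lemma}\label{lem:odd}
Suppose there are morphisms \(\phi\colon F_\lambda\to F_{\lambda'}\) and \(\phi'\colon F_{\lambda'}\to F_\lambda\) with \(\phi^\ast\chi_{\lambda'}=\chi_\lambda\) and \(\phi'^\ast\chi_\lambda=\chi_{\lambda'}\). Then \(\lambda\sim\lambda'\).
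\end{lemma}

\begin{proof}
Translations act trivially on cohomology, so we may assume that \(\phi\) and \(\phi'\) are isogenies. We first find an isogeny \(f\colon F_\lambda\to F_{\lambda'}\) of odd degree with \(f^\ast\chi_{\lambda'}=\chi_\lambda\).

The dual \(\widehat{\phi'}\) pulls \(\chi_{\lambda'}\) back to \((\deg\phi')\chi_\lambda\). If \(\phi\) or \(\phi'\) has odd degree, take \(f=\phi\) or \(f=\widehat{\phi'}\) respectively. Otherwise take \(f=\phi+\widehat{\phi'}\). Then \(f^\ast\chi_{\lambda'}=\chi_\lambda\) and
\[
 \deg f=\deg\phi+\deg\phi'+\tr(\phi'\phi).
\]
On \(H^1(F_\lambda,\ZZ/2)\), the endomorphism \(\phi'\phi\) has determinant \(0\) and fixes \(\chi_\lambda\). Its trace is therefore odd, and so is \(\deg f\).

Now identify \(H^1(A,\ZZ/2)\) with \(\Hom(A[2],\ZZ/2)\) for each elliptic curve \(A\). The kernel of \(\chi_\lambda=\theta\circ\pi\) is \(\ker\pi\), and likewise for \(\lambda'\). Hence \(f\) descends to an isogeny \(E_\lambda\to E_{\lambda'}\) of odd degree. It maps the image of \(F_\lambda[2]\) onto the image of \(F_{\lambda'}[2]\). The first image is \(\ker\tau\). The divisor of \(x^2-1\) is twice a divisor linearly equivalent to \(T_\lambda-O\), so \(\tau\) is the Weil pairing with \(T_\lambda\). Thus \(\ker\tau=\{O,T_\lambda\}\). The same holds for \(\lambda'\).
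\end{proof}

\section{The Threefolds \(X_\lambda\)}
\label{sec:threefolds}

\subsection{Smooth models}
\label{ssec:models}

It is convenient to allow a third polynomial. Let \(a,b,c\in\CC[t]\) be separable, pairwise coprime and of even degree, with \(a,b\) nonconstant. Consider
\begin{equation}\label{eq:conic-c}
 c\,w^2=aq_2\,u^2+bq_1\,v^2.
\end{equation}
By Tsen's theorem \((ca,cb)=(q_1,q_2)=0\). So the Brauer class of this conic is
\begin{equation}\label{eq:alpha}
 \alpha_\lambda(x)=(caq_2,cbq_1)=(ca,q_1)+(cb,q_2)\in\Br\CC(t,x).
\end{equation}

Regard \(a,b,c,q_1,q_2\) as binary forms. All degrees are even, so \eqref{eq:conic-c} defines a hypersurface in a \(\PP^2\)-bundle over \(\PP^1\times\PP^1\). The three coefficients never vanish together. Where two of them vanish, their differentials are independent, and the hypersurface is smooth over such a point. It follows that there is exactly one singular point over each point of
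\[
 \Sigma=\{a=q_2=0\}\cup\{b=q_1=0\},
\]
and that there are no others. Each is an ordinary double point.

Let \(X_\lambda^c\) be the blowup of these points, and put \(X_\lambda=X_\lambda^1\). As \(\lambda\) varies, the double points form a finite \'etale cover of \(\Lambda\). So the \(X^c_\lambda\) are the fibers of a smooth projective morphism to \(\Lambda\). They are birational to conic bundles over a rational surface, hence rationally connected.

\subsection{The Brauer group}

Let \(c=1\). By \eqref{eq:alpha}, the two symbols define the same class
\[
 \beta=(a,q_1)=(b,q_2)\in\Br\CC(X_\lambda).
\]
The following computation is of the kind carried out in \cite{am}.

\begin{proposition}\label{prop:brauer}
The group \(\Br X_\lambda\) has order two and is generated by \(\beta\). In particular, \(X_\lambda\) is not stably rational.
\end{proposition}

\begin{proof}
Put \(D_1=\{aq_1=0\}\) and \(D_2=\{bq_2=0\}\) in \(\PP^1\times\PP^1\). These are the ramification divisors of \((a,q_1)\) and \((b,q_2)\), and \(D_1\cap D_2=\Sigma\). So \((a,q_1)\) is neither \(0\) nor \(\alpha_\lambda\) in \(\Br\CC(t,x)\). Hence \(\beta\neq0\).

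Let \(\nu\) be a divisorial valuation of \(\CC(X_\lambda)\), with center \(\xi\) on \(\PP^1\times\PP^1\). If \(\xi\notin D_1\) or \(\xi\notin D_2\), then one of the two symbols has unit entries at \(\xi\), up to squares. If \(a=q_2=0\) at \(\xi\), then \(q_1\) is a unit whose reduction is a constant, hence a square. So \((a,q_1)\) has trivial residue at \(\nu\). If \(b=q_1=0\) at \(\xi\), the same argument applies to \((b,q_2)\). Thus \(\beta\) is unramified.

Conversely, an element of \(\Br X_\lambda\) comes from some \(\delta\in\Br\CC(t,x)\). Let \(\Gamma\subset\PP^1\times\PP^1\) be an irreducible curve. The fiber of \(X_\lambda\) over the generic point of \(\Gamma\) is integral. Its field of constants is \(\CC(\Gamma)\) if \(\Gamma\not\subset D_1\cup D_2\). Otherwise it is the quadratic extension defined by the residue \(\partial_\Gamma\alpha_\lambda\). The residue \(\partial_\Gamma\delta\) dies in this field, so \(\partial_\Gamma\delta=\epsilon_\Gamma\,\partial_\Gamma\alpha_\lambda\) with \(\epsilon_\Gamma\in\ZZ/2\).

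Where two components of the same \(D_i\) meet, both residues of \(\alpha_\lambda\) ramify, and no other component of \(D_1\cup D_2\) passes through the point. The reciprocity law \cite[Theorem 1]{am} at that point shows that the two values of \(\epsilon_\Gamma\) agree. So \(\epsilon_\Gamma\) has a constant value \(\epsilon_i\) on \(D_i\). Then \(\delta-\epsilon_1(a,q_1)-\epsilon_2(b,q_2)\) lies in \(\Br(\PP^1\times\PP^1)=0\).
\end{proof}

\section{Stable Birational Maps from Isogenies}
\label{sec:equivalence}

In this section \(a,b,c\) are arbitrary polynomials as in Section \ref{ssec:models}.

\begin{theorem}\label{thm:equivalence}
If \(\lambda\sim\lambda'\), then \(X^c_\lambda\times\PP^5\) is birational to \(X^c_{\lambda'}\times\PP^5\).
\end{theorem}

We construct a field which is purely transcendental of degree five over both function fields. Fix an isogeny \(f\) of odd degree with \(f(T_\lambda)=T_{\lambda'}\), and write \(f(e_i,0)=(e_i',0)\). Then \(e_1'=1\), \(e_2'=-1\) and \(\{e_3',e_4'\}=\{\pm\sqrt{\lambda'}\}\). Put
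\[
 K=\CC(t),\qquad\gamma_1=\gamma_2=ca,\qquad\gamma_3=\gamma_4=cb.
\]
By \eqref{eq:alpha},
\[
 \alpha_\lambda(x)=\sum_i(\gamma_i,x-e_i),\qquad\alpha_{\lambda'}(x')=\sum_i(\gamma_i,x'-e_i').
\]

\subsection{A correspondence}

Let \(M_i=K(\sqrt{\gamma_i})\), with norm form \(N_i\). Let \(\PP^7_K\) be the projective space of \(M_1\oplus\cdots\oplus M_4\). Define
\[
 W\subset\mathbb A^1_K\times\mathbb A^1_K\times\PP^7_K
\]
as the variety of points \((x,x',[\xi_1:\cdots:\xi_4])\) at which all \(x-e_i\), \(x'-e_i'\) and \(N_i(\xi_i)\) are nonzero, and
\begin{equation}\label{eq:W}
 \frac{(x-e_i)\,N_i(\xi_i)}{x'-e_i'}\quad\text{is independent of }i.
\end{equation}
The substitution \(\xi_i\mapsto\xi_i^{-1}\) exchanges the roles of \((x,e_i)\) and \((x',e_i')\).

Over \(\overline K\) we can write \(N_i=\xi_i^+\xi_i^-\). One may choose \(x\), \(x'\), the \(\xi_i^+\) and the common value in \eqref{eq:W} freely, and solve for the \(\xi_i^-\). Hence \(W\) is geometrically integral, and so is its generic fiber \(V\) over the \(x\)-line.

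\begin{lemma}\label{lem:same}
We have \(\alpha_\lambda(x)=\alpha_{\lambda'}(x')\) in \(\Br K(W)\).
\end{lemma}

\begin{proof}
Choose affine coordinates for the generic point, and let \(\rho\in K(W)^\ast\) be the common value in \eqref{eq:W}. Since \((\gamma_i,N_i(\xi_i))=0\), the sum of the two classes is \((\gamma_1\gamma_2\gamma_3\gamma_4,\rho)\). The first entry is a square.
\end{proof}

\subsection{Rationality of the fibers}

\begin{lemma}\label{lem:fiber}
The variety \(V\) becomes rational of dimension five over \(L=\CC(X^c_\lambda)\).
\end{lemma}

\begin{proof}
Put \(d_i=\prod_{j\neq i}(e_i'-e_j')^{-1}\in\CC^\ast\). Then \(\sum_i d_i(e_i')^m=0\) for \(m=0,1,2\). So the plane spanned by \((1,1,1,1)\) and \((e_1',\ldots,e_4')\) is cut out by the linear forms \(\sum d_iy_i\) and \(\sum d_ie_i'y_i\). Condition \eqref{eq:W} says that the vector with entries \((x-e_i)N_i(\xi_i)\) lies in this plane, and it then determines \(x'\). Thus \(V\) is an open subset of the intersection of the quadrics
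\[
 Q_0=\sum_id_i(x-e_i)N_i(\xi_i),\qquad Q_1=\sum_id_ie_i'(x-e_i)N_i(\xi_i).
\]
We check the hypotheses of Lemma \ref{lem:quadrics} over \(L\).

Geometrically, \(V\) is stable under the torus which acts by \(\xi_i^\pm\mapsto r_i^{\pm1}\xi_i^\pm\). The eight characters are distinct, and no coordinate \(\xi_i^\pm\) vanishes on \(V\). So \(V\) lies in no hyperplane.

The differentials \(dN_i\) are independent at every point of \(V\), and the \(e_i'\) are distinct. So \(dQ_0\) and \(dQ_1\) are independent at every point of \(V\). By Lemma \ref{lem:lattes}, a \(K(x)\)-point of \(V\) is given by \(x'=\psi(x)\) and \(\xi_i=g_i(x)\).

Finally, the constants \(d_i\) are squares, so
\[
 sQ_0-Q_1\cong\mathop{\perp}_{i=1}^4h_i\langle1,\gamma_i\rangle,\qquad h_i=(s-e_i')(x-e_i).
\]
The form \(\mathop{\perp}_i\langle1,\gamma_i\rangle\) is hyperbolic, because \(\gamma_1=\gamma_2\) and \(\gamma_3=\gamma_4\). So \(sQ_0-Q_1\) is Witt equivalent to the sum of the Pfister forms \(\langle1,h_i\rangle\otimes\langle1,\gamma_i\rangle\). Its discriminant is trivial, and its Clifford invariant is
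\[
 \sum_i(\gamma_i,h_i)=\alpha_{\lambda'}(s)+\alpha_\lambda(x).
\]
The second term vanishes over \(L\). The first is the class of a quaternion algebra by \eqref{eq:alpha}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
By Lemma \ref{lem:same}, the conics with classes \(\alpha_\lambda(x)\) and \(\alpha_{\lambda'}(x')\) are isomorphic over \(K(W)\). Let \(\Omega\) be their common function field over \(K(W)\). Using the first conic, we see that \(\Omega\) is the function field of \(V\) over \(\CC(X^c_\lambda)\). By Lemma \ref{lem:fiber} it is purely transcendental of degree five over \(\CC(X^c_\lambda)\).

The dual isogeny sends \((e_i',0)\) to \((e_i,0)\). By the symmetry of \(W\), the same argument shows that \(\Omega\) is purely transcendental of degree five over \(\CC(X^c_{\lambda'})\).
\end{proof}

\section{Recovering the Isogeny Class}
\label{sec:recover}

In this section \(c=1\).

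\subsection{Strategy}

\begin{definition}
Let \(Y\) be a smooth projective complex curve and \(\eta\in H^1(Y,\ZZ/2)\). We say that \(X_\lambda\) \textbf{kills} \(\eta\) if
\[
 \beta\cup\eta=0\quad\text{in }H^3(\CC(X_\lambda\times Y),\ZZ/2).
\]
\end{definition}

By Proposition \ref{prop:brauer}, a stable birational equivalence between \(X_\lambda\) and \(X_{\lambda'}\) matches the two classes \(\beta\). Purely transcendental extensions are injective on cohomology. So stably birational threefolds \(X_\lambda\) and \(X_{\lambda'}\) kill the same classes.

We show that \(X_\lambda\) kills \(\chi_\lambda\). We then show that, on curves defined over a suitable subfield, it kills only pullbacks of \(\chi_\lambda\).

\subsection{A vanishing product}

\begin{proposition}\label{prop:kills}
The threefold \(X_\lambda\) kills \(\chi_\lambda\in H^1(F_\lambda,\ZZ/2)\).
\end{proposition}

\begin{proof}
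We first work in \(\CC(F_\lambda)(x)\). Let \(e=1\) if \(i=1\), and \(e=\sqrt\lambda\) if \(i=2\). Put \(m=(x-e)/(x+e)\) and \(r=y_i/(z+e)\). Then \(r^2=(z-e)/(z+e)\) and
\[
 m-r^2=\frac{2e(x-z)}{(x+e)(z+e)}.
\]
We have \((m,r^2-m)=0\). Modulo squares, \(m\) equals \(q_i(x)\) and \(z+e\) equals \(z-e\). Also \((q_i(x),x+e)=0\) by Tsen's theorem. Therefore
\[
 (q_i(x),z-e)=(q_i(x),x-z).
\]
Now use the two expressions for \(\beta\). Over \(\CC(X_\lambda\times F_\lambda)\) we get
\begin{align*}
 \beta\cup(z-1)&=(a,q_1,z-1)=(a,q_1,x-z)=\beta\cup(x-z),\\
 \beta\cup(z-\sqrt\lambda)&=(b,q_2,z-\sqrt\lambda)=(b,q_2,x-z)=\beta\cup(x-z).
\end{align*}
Adding the two lines gives \(\beta\cup\chi_\lambda=0\).
\end{proof}

\subsection{Colliding roots}

Let \(k\subset\CC\) be an algebraically closed subfield. A place \(\CC\to k\cup\{\infty\}\) which is the identity on \(k\) sends the roots of \(a\) and \(b\) to points of \(\PP^1(k)\).

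\begin{definition}
We say that \(a\) and \(b\) \textbf{collide over} \(k\) if, for some such place, some \(t_0\in k\) is the image of an odd number of roots of \(a\) and of an odd number of roots of \(b\).
\end{definition}

\begin{proposition}\label{prop:only}
Suppose that \(\lambda\in k\), that \(Y\) is defined over \(k\), and that \(a\) and \(b\) collide over \(k\). If \(X_\lambda\) kills \(\eta\in H^1(Y,\ZZ/2)\), then \(\eta=\phi^\ast\chi_\lambda\) for a morphism \(\phi\colon Y\to F_\lambda\).
\end{proposition}

\begin{proof}
Represent \(\eta\) by \(h\in k(Y)^\ast\). Extend the place to \(\CC(Y)(t,x,u)\) by the Gauss valuation. The residue field is \(k(Y)(t,x,u)\). After multiplying \(a\) and \(b\) by constants, which are squares, we may assume that they are units. Their reductions \(\bar a,\bar b\in k[t]\) both vanish to odd order at \(t_0\).

The field \(\CC(X_\lambda\times Y)\) is obtained by adjoining a square root of \(aq_2u^2+bq_1\). This is a unit whose reduction is not a square. So the valuation extends, with residue field
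\[
 \kappa=k(Y)(t,x,u)\Bigl(\sqrt{\bar aq_2u^2+\bar bq_1}\Bigr).
\]
By hypothesis \((a,q_1,h)=0\). Lemma \ref{lem:specialize} gives \((\bar a,q_1,h)=0\) over \(\kappa\).

Put \(s=t-t_0\). Up to squares, \(\bar a=sa_1\) and \(\bar b=sb_1\), where \(a_1,b_1\in k[t]\) do not vanish at \(t_0\). Rescale the coordinates of the conic, so that its equation becomes \(sw^2=a_1q_2u^2+b_1q_1\). Then
\[
 \kappa=k(Y)(x,w,s)\left(\sqrt{\frac{sw^2-b_1q_1}{a_1q_2}}\right).
\]
The radicand is a unit for the \(s\)-adic valuation, and its reduction equals \(q_1q_2\) up to squares. Hence this valuation extends to \(\kappa\) with uniformizer \(s\) and residue field \(k(E_\lambda\times Y)(w)\). The residue of \((sa_1,q_1,h)\) is \((q_1,h)\). We conclude that
\[
 (q_1,h)=0\quad\text{in }\Br k(E_\lambda\times Y).
\]

The rest is the usual description of the Brauer group of a product of curves; compare \cite{sz}. The Brauer group of \(E_\lambda\times Y\) injects into that of its function field. By the Kummer sequence, \(\tau\otimes\eta\in H^2(E_\lambda\times Y,\ZZ/2)\) is therefore the class of a divisor. Up to divisors pulled back from the two factors, every divisor is linearly equivalent to the graph of a morphism \(g\colon Y\to E_\lambda\). The graph is the pullback of the diagonal of \(E_\lambda\), whose K\"unneth component in \(H^1\otimes H^1\) is \(\tau\otimes\theta+\theta\otimes\tau\). So for some \(g\),
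\[
 \tau\otimes\eta=\tau\otimes g^\ast\theta+\theta\otimes g^\ast\tau.
\]
Thus \(g^\ast\tau=0\) and \(g^\ast\theta=\eta\). By the first equality, \(g\) lifts to a morphism \(\phi\colon Y\to F_\lambda\). By the second, \(\phi^\ast\chi_\lambda=\eta\).
\end{proof}

\begin{corollary}\label{cor:converse}
Suppose that \(\lambda,\lambda'\in k\), and that \(a\) and \(b\) collide over \(k\). If \(X_\lambda\) and \(X_{\lambda'}\) are stably birational, then \(\lambda\sim\lambda'\).
\end{corollary}

\begin{proof}
By Proposition \ref{prop:kills}, both threefolds kill both \(\chi_\lambda\) and \(\chi_{\lambda'}\). Apply Proposition \ref{prop:only} to \(X_{\lambda'}\) and \(\chi_\lambda\), and then to \(X_\lambda\) and \(\chi_{\lambda'}\). This gives the two morphisms required by Lemma \ref{lem:odd}.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}
Theorem \ref{thm:equivalence} gives (iii)\(\Rightarrow\)(ii), and (ii)\(\Rightarrow\)(i) is clear.

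For (i)\(\Rightarrow\)(iii), let \(k\) be the algebraic closure of the field generated by \(\lambda\), \(\lambda'\) and the roots of \(b\). By Corollary \ref{cor:converse}, it is enough to show that \(a\) and \(b\) collide over \(k\). Let \(r_1,\ldots,r_n\) be the roots of \(a\), where \(n\geq6\). They generate an extension of \(k\) of transcendence degree at least \(n-2\). So we may assume that \(r_1,\ldots,r_{n-2}\) are algebraically independent over \(k\).

Choose three roots \(t_1,t_2,t_3\) of \(b\). Define a \(k\)-algebra homomorphism
\[
 k[r_1,\ldots,r_{n-2}]\to k
\]
by sending \(r_i\) to \(t_i\) for \(i\leq3\), and the remaining generators to a point which is not a root of \(b\). Since \(k\) is algebraically closed, this homomorphism extends to a place \(\CC\to k\cup\{\infty\}\). At least one \(t_i\) is the image of neither \(r_{n-1}\) nor \(r_n\). It is then the image of exactly one root of \(a\) and exactly one root of \(b\).

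The last two assertions follow from Proposition \ref{prop:brauer} and Lemma \ref{lem:dense}.
\end{proof}

\section{Comparison with Birational Equivalence}
\label{sec:birational}

Each root of \(c\) contributes a copy of \(E_\lambda\) to the intermediate Jacobian of \(X^c_\lambda\). This lets us distinguish birational types inside a stable birational class.

\begin{theorem}\label{thm:birational}
Let \(\deg a=\deg b=2\), and fix \(\lambda_0\in\Lambda\). Let \(\deg c=2n\geq22\). Assume that the roots of \(c\) are algebraically independent over the field generated by \(\lambda_0\) and the roots of \(ab\). Then the infinitely many threefolds \(X^c_\lambda\) with \(\lambda\sim\lambda_0\) have the following properties:
\begin{enumerate}[(i)]
 \item they are stably birational to one another;
 \item they are not stably rational;
 \item each is birational to only finitely many of the others.
\end{enumerate}
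\end{theorem}

Part (i) is Theorem \ref{thm:equivalence}. Let \(k\) be the algebraic closure of the field generated by \(\lambda_0\) and the roots of \(ab\). It contains every \(\lambda\sim\lambda_0\). We fix such a \(\lambda\).

\subsection{Stable irrationality}

\begin{proof}[Proof of (ii)]
Choose \(t_1,\ldots,t_n,d_1,\ldots,d_n\in\CC\) algebraically independent over \(k\), and put
\[
 c_\varepsilon=\prod_j\bigl((t-t_j)^2-d_j^2\varepsilon^2\bigr).
\]
The roots of \(c_\varepsilon\) are algebraically independent over \(k\). Stable rationality does not change under extensions of algebraically closed fields. So it is enough to treat \(X_\lambda^{c_\varepsilon}\) over an algebraic closure of \(\CC((\varepsilon))\).

Let \(\mathcal C\) be the blowup of \(\PP^1_{\CC[[\varepsilon]]}\) at the points \(t_j\) of the special fiber, with exceptional curves \(G_j\). The divisor of \(c_\varepsilon\) on \(\mathcal C\) is \(2\sum G_j\) plus \(2n\) disjoint sections. Two of these sections meet each \(G_j\), away from the nodes of the special fiber. Remove the square factor \(2\sum G_j\) from \(c_\varepsilon\), and form the conic bundle \eqref{eq:conic-c} over \(\mathcal C\times\PP^1\). Then blow up its eight sections of double points.

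The resulting scheme is smooth over \(\mathcal C\) near the nodes of the special fiber, because \(a\), \(b\) and the new coefficient are invertible there. Elsewhere it is smooth over \(\CC[[\varepsilon]]\), as in Section \ref{ssec:models}. It is therefore strictly semistable. Its special fiber consists of \(X_\lambda\) and disjoint components \(B_1,\ldots,B_n\). Each \(B_j\) meets \(X_\lambda\) in a conic bundle over \(\PP^1\), which is a rational surface. Moreover \(B_j\) is birational to
\[
 (\sigma^2-1)w^2=q_2u^2+q_1v^2,
\]
where \(\sigma\) is a coordinate on \(G_j\). The substitution \(w'=\sigma w\) turns this into a smooth quadric surface over \(\CC(x)\) with a point. So \(B_j\) is rational.

The sum in Theorem \ref{thm:ns} thus equals \([X_\lambda]\). This is not \([\mathrm{pt}]\), by Proposition \ref{prop:brauer}.
\end{proof}

\subsection{The intermediate Jacobian}

Blow up the eight points of \(\Sigma\subset\PP^1\times\PP^1\). Remove the squares of the exceptional curves from the coefficients of \eqref{eq:conic-c}. We obtain a standard conic bundle birational to \(X_\lambda^c\). Its discriminant \(\Delta\) is a connected nodal curve with smooth rational components. The discriminant double cover \(\widetilde\Delta\to\Delta\) is as follows.
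\begin{itemize}
 \item There are four components \(H_i=\{x=e_i\}\). Their covers are \(y^2=ca\) for \(i=1,2\), and \(y^2=cb\) for \(i=3,4\).
 \item There are \(2n\) components given by \(c=0\). Each meets all four \(H_i\), and its cover is \(E_\lambda\).
 \item The two components \(a=0\) meet only \(H_1\) and \(H_2\). The two components \(b=0\) meet only \(H_3\) and \(H_4\). Their covers are rational.
\end{itemize}
On each component, the cover is branched exactly at the nodes of \(\Delta\).

The intermediate Jacobian of this conic bundle is the Prym variety \((P,\Xi)\) of \(\widetilde\Delta\to\Delta\); see \cite{beauville-ij} and \cite[\S10]{shokurov}. Let \(J_a\) and \(J_b\) be the Jacobians of \(y^2=ca\) and \(y^2=cb\). The Jacobian of the normalization of \(\widetilde\Delta\) is
\[
 R=E_\lambda^{2n}\times J_a^2\times J_b^2,
\]
with the product polarization \(\Theta\). By \cite[\S3]{beauville-schottky}, pullback of line bundles is an isogeny \(g\colon P\to R\) with \(g^\ast\Theta\equiv2\Xi\). Its dual \(j\colon R\to P\) therefore satisfies \(jg=2\) and \(gj=2\). Hence
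\[
 j^\ast\Xi\equiv2\Theta,\qquad\ker j=g(P[2]).
\]

The curves \(y^2=ca\) and \(y^2=cb\) are generic hyperelliptic curves of genus \(n\). So \(J_a\) and \(J_b\) are simple \cite{zarhin}. It follows that \(A=j(E_\lambda^{2n})\) contains every elliptic curve in \(P\) through the origin.

\begin{lemma}\label{lem:kernel}
The kernel of \(j\) on \(E_\lambda^{2n}\) is contained in \(\{0,(T_\lambda,\ldots,T_\lambda)\}\).
\end{lemma}

\begin{proof}
Let \(\mathcal L\in P[2]\), and let \(\iota\) be the covering involution. Then \(\iota^\ast\mathcal L\cong\mathcal L^{-1}\cong\mathcal L\), so \(\iota\) lifts to an involution of \(\mathcal L\). Let \(Z\) be the set of nodes at which the lift acts by \(-1\).

Take a component of \(\Delta\), and let \(Z'\) be the part of \(Z\) lying on it. On the double cover of this component, \(\mathcal L\) is \(\mathcal O(Z')\) twisted by a line bundle from \(\PP^1\). It has degree zero, so \(Z'\) has even cardinality. It is trivial if and only if \(Z'\) contains none or all of the branch points.

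Suppose that \(g(\mathcal L)\in E_\lambda^{2n}\). Then each \(H_i\) has none or all of its nodes in \(Z\). By parity on a component \(a=0\), the same alternative holds for \(H_1\) and \(H_2\). Likewise it holds for \(H_3\) and \(H_4\). So \(\mathcal L\) is either trivial on every copy of \(E_\lambda\), or has class \(T_\lambda\) on every copy.
\end{proof}

In particular, the \(2n\) factors of \(E_\lambda^{2n}\) embed in \(P\) as elliptic curves of degree two with respect to \(\Xi\).

\begin{lemma}\label{lem:factor}
Some indecomposable factor of \((P,\Xi)\) is not a Jacobian and contains \(E_\lambda\) as an elliptic curve of degree two.
\end{lemma}

\begin{proof}
We first show that \(\Xi\) is not principal on any nonzero abelian subvariety \(B\subset A\). Suppose that it is. Let \(B'\subset E_\lambda^{2n}\) be the identity component of the preimage of \(B\). By Lemma \ref{lem:kernel},
\[
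 2\geq\deg(B'\to B)=\chi(2\Theta|_{B'})=2^{\dim B}\chi(\Theta|_{B'}).
\]
So \(B'\) is an elliptic curve with \(\Theta\cdot B'=1\), and \(B'\to B\) has degree two. By the first property, \(B'\) is one of the \(2n\) factors. These embed in \(P\), which contradicts the second property.

Hence every indecomposable factor of \(P\) has \(J_a\) or \(J_b\) as an isogeny factor. So there are at most four of them, and none is an elliptic curve. An elliptic curve of degree two lies in a single factor. Otherwise it would project to an elliptic curve of degree one, and such a curve splits off.

Since \(2n\geq22\), some factor \(N\) contains at least six of the \(2n\) copies of \(E_\lambda\). In particular \(\dim N\geq6\). Suppose that \(N\) is the Jacobian of a curve. Each copy then defines a double cover from this curve to an elliptic curve, and distinct copies give distinct involutions. By the Castelnuovo--Severi inequality, a curve with two such involutions has genus at most five. So \(N\) is not a Jacobian.
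\end{proof}

\begin{proof}[Proof of (iii)]
By Clemens and Griffiths \cite[\S3]{cg}, the indecomposable factors of the intermediate Jacobian which are not Jacobians are birational invariants. Suppose that \(\lambda'\sim\lambda_0\), and that \(X^c_{\lambda'}\) is birational to \(X^c_\lambda\). By Lemma \ref{lem:factor}, applied to \(\lambda'\), the curve \(E_{\lambda'}\) occurs as an elliptic curve of degree two in \((P,\Xi)\). A polarized abelian variety has only finitely many abelian subvarieties of a given degree. So there are finitely many possibilities for \(E_{\lambda'}\), and hence for \(\lambda'\).
\end{proof}

\section{Special Cases}
\label{sec:special}

\subsection{Nodal Fano threefolds}

Take \(a=t^2-\mu\) and \(b=t^2-1\) with \(\mu\in\Lambda\), and write \(X_{\lambda,\mu}\) for \(X_\lambda\). Equation \eqref{eq:conic} becomes
\[
 w^2=(t^2-\mu)(x^2-\lambda)u^2+(t^2-1)(x^2-1)v^2.
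\]
This is a double cover of \(\PP^1\times\PP^1\times\PP^1\) branched along a divisor of degree \((2,2,2)\). It is a Fano threefold with eight nodes.

\begin{theorem}
If \(\lambda\sim\lambda'\) and \(\mu\sim\mu'\), then \(X_{\lambda,\mu}\) and \(X_{\lambda',\mu'}\) are stably birational. In particular, every stable birational class is dense in \(\Lambda\times\Lambda\). If \(\mu\) is transcendental over \(\QQ(\lambda,\lambda')\), then \(X_{\lambda,\mu}\) and \(X_{\lambda',\mu}\) are stably birational only when \(\lambda\sim\lambda'\).
\end{theorem}

\begin{proof}
The equation is symmetric in \((x,\lambda)\) and \((t,\mu)\), so Theorem \ref{thm:equivalence} applies to either parameter. Density follows from Lemma \ref{lem:dense}. For the last assertion, let \(k\) be the algebraic closure of \(\QQ(\lambda,\lambda')\). A place with \(\mu\mapsto1\) shows that \(a\) and \(b\) collide over \(k\). Now apply Corollary \ref{cor:converse}.
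\end{proof}

\subsection{An isogeny of degree three}

Let \(\psi=x(4x^2+5)/(8x^2+1)\), one of Jacobi's cubic transformations. Then
\[
 \psi^2-1=(x^2-1)\frac{(4x^2-1)^2}{(8x^2+1)^2},\qquad
 \psi^2-\frac{125}{128}=\Bigl(x^2-\frac5{32}\Bigr)\frac{(8x^2-5)^2}{4(8x^2+1)^2}.
\]
Also \(\psi(\pm1)=\pm1\). So \(\psi\) lifts to an isogeny \(E_{5/32}\to E_{125/128}\) of degree three which respects the marked points. By Theorem \ref{thm:equivalence}, the threefolds \(X_{5/32}\) and \(X_{125/128}\) are stably birational for every choice of \(a\) and \(b\) as in Section \ref{ssec:setup}.

\end{document}
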